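# Cells with many facets are spherical: large deviations for convex position in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a large deviation principle for $n$ half-spaces, or $n$ points, in convex position in $\mathbb R^d$, for every $d\ge2$. The rate is a weighted affine surface area. We deduce that Poisson–Voronoi cells and isotropic Poisson hyperplane cells with many facets are asymptotically balls, and we find the probability of $n$ facets up to a factor $e^{o(n)}$. Voronoi cells with many facets do not cluster, and the maximal degree of the Poisson–Delaunay graph is concentrated on two values in every dimension. We also solve Kendall's problem for the mean width and extend Bárány's asymptotic solution of Sylvester's problem to all dimensions.

## 1. Introduction

Throughout,
$$d\ge2,\qquad m=d-1,\qquad \alpha=\frac{d-1}{d+1},\qquad\text{so that}\quad \frac1\alpha=1+\frac2m .$$
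The unit ball $B\subset\mathbb R^d$ has volume $\kappa$. The unit sphere $\mathbb S$ has surface measure $du$, of total mass $\omega=d\kappa$. Let $\mathcal K$ be the space of nonempty compact convex sets with the Hausdorff metric $d_H$. We write $h_K$ for the support function of $K$, $|A|$ for the Lebesgue measure of a set $A$, and $F(P)$ for the number of facets of a polytope $P$.

### 1.1 Previous results

Chenavier and Robert [CR] describe the extreme cells of a Poisson–Voronoi tessellation through the Palm distribution of one extreme cell. Applying this to a given characteristic requires knowing how rare an extreme cell is and what it looks like. For the number of facets, neither was known precisely.

**Probabilities.** Bonnet, Calka and Reitzner [BCR] showed, for the typical cell of a Poisson hyperplane tessellation, that $n^{2/m}\,\mathbb P(F=n)^{1/n}$ stays between two positive constants. The same holds for Voronoi cells [Bo, BC]. The existence of a limit is part of an open problem posed in [BCR]. Planar asymptotics were derived by methods of statistical physics in [H1, HC]. Hilhorst [H2] gave a heuristic theory for $d\ge3$ which assumes that the cell becomes spherical.

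**Shapes.** Cells of large volume are nearly spherical in the isotropic models [HRS, HS]. As recorded in [BCR], the corresponding question ("Kendall's problem") remained open for the number of facets, and for the mean width of hyperplane cells. That paper proves that such cells are not too elongated.

**Extremes.** Bonnet and Chenavier [BC] proved that the maximal Delaunay degree in a large window is concentrated on two values if $d=2$, and on $\lfloor (d+5)/2\rfloor$ values in general. They conjectured that two values always suffice. Bonnet and Gordon [BG] reduced the number for $d\ge3$, but reached two only in the plane.

**Sylvester's problem.** Let $s_n(K)$ be the probability that $n$ independent uniform points of a convex body $K$ are in convex position. Bárány [B1] found $\lim n^2s_n(K)^{1/n}$ and the limit shape in the plane. For $d\ge3$ he proved [B2] that $n^{2/m}s_n(K)^{1/n}$ stays between two positive constants.

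### 1.2 New results

A single constant $b=b_d\in(0,\infty)$, defined in (2.3), governs all these problems.

Let $\eta$ be a Poisson process of intensity 1 in $\mathbb R^d$. Let $Z$ be the Voronoi cell of $0$ in $\eta\cup\{0\}$. Put
$$p_n=\mathbb P(F(Z)=n),\qquad \bar p_n=\mathbb P(F(Z)\ge n),\qquad r_n=\tfrac12(n/\kappa)^{1/d},\qquad \Lambda=d\,b\,\omega^{2/m}.$$

**Theorem 1 (Voronoi cells).** We have $n^{2/m}p_n^{1/n}\to\Lambda$. Moreover, let $\varepsilon>0$ and let $g:\mathbb S\to\mathbb R$ be continuous. There is $c>0$ such that for large $n$, given $F(Z)=n$, with probability at least $1-e^{-cn}$,
$$(1-\varepsilon)r_nB\subset Z\subset(1+\varepsilon)r_nB\qquad\text{and}\qquad \Big|\frac1n\sum_{i=1}^n g(u_i)-\frac1\omega\int g\,du\Big|\le\varepsilon ,$$
where $u_1,\dots,u_n$ are the outer unit normals of the facets.

For $x\in\eta$, let $\deg x$ be the number of facets of its cell, which is its Delaunay degree. Let $W_\rho=\rho^{1/d}[-\frac12,\frac12]^d$ and $\Delta_\rho=\max\{\deg x:x\in\eta\cap W_\rho\}$, with $\max\emptyset=0$.

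**Theorem 2 (extremes).**

(a) If $\rho,n\to\infty$ with $\rho\bar p_n\to\tau\in(0,\infty)$, then $\rho^{-1/d}\{x\in\eta\cap W_\rho:\deg x\ge n\}$ converges in distribution to a Poisson process of intensity $\tau$ on $W_1$.

(b) $\sup_n|\mathbb P(\Delta_\rho<n)-e^{-\rho\bar p_n}|\to0$ as $\rho\to\infty$.

(c) There are integers $k_\rho$ with $\mathbb P(\Delta_\rho\in\{k_\rho,k_\rho+1\})\to1$ and
$$k_\rho=\frac{\frac m2\log\rho}{\log\log\rho-\log\log\log\rho+\log\frac m2-\frac m2\log\Lambda+o(1)}.$$

(d) For each $\varepsilon>0$, with probability tending to 1, every cell attaining $\Delta_\rho$ lies between the balls of radii $(1\pm\varepsilon)r_{\Delta_\rho}$ about its nucleus.

In the language of [CR], part (a) says that the extremal index is 1 and all clusters have size 1. Part (c) proves the conjecture of [BC].

**Theorem 3 (hyperplane cells).** Let $Y$ be the zero cell or the typical cell of a stationary Poisson hyperplane tessellation whose directional distribution has a positive continuous density. Then $n^{2/m}\mathbb P(F(Y)=n)^{1/n}$ converges to a limit in $(0,\infty)$.

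In the isotropic case the limit is $b\,\omega^{2/m}$. In that case, let $Y^*$ be the homothetic copy of $Y$ with Steiner point $0$ and mean width 2. For every $\varepsilon>0$, the probability $\mathbb P(d_H(Y^*,B)\ge\varepsilon\mid F(Y)=n)$ decays exponentially in $n$, and
$$\lim_{a\to\infty}\mathbb P\big(d_H(Y^*,B)\ge\varepsilon\ \big|\ Y\text{ has mean width}>a\big)=0 .$$

The affine surface area $\operatorname{as}(L)$ is the integral over $\partial L$ of the generalized Gauss curvature to the power $1/(d+1)$. It is $0$ if $L$ has empty interior.

**Theorem 4 (Sylvester's problem).** For every convex body $K$ of volume 1,
$$\lim_{n\to\infty} n^{2/m}s_n(K)^{1/n}=b\,\max_{L\in\mathcal K,\ L\subset K}\operatorname{as}(L)^{1/\alpha}.$$
For each $\varepsilon>0$, given convex position, the convex hull is within $\varepsilon$ of the set of maximizers except with exponentially small probability. If $K$ is an ellipsoid, the only maximizer is $K$.

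Comparison with [B1] gives $b_2=e^2/4$. The planar limits in Theorem 1 and in the isotropic case of Theorem 3 are therefore $2\pi^2e^2$ and $\pi^2e^2$, as predicted in [H1] and [HC].

We have no closed form for $b_d$ when $d\ge3$. Our error in the logarithms of the probabilities is $o(n)$, whereas [BCR] ask about an error of order $\log n$. We do not prove that the maximizer in Theorem 4 is unique for general $K$.

### 1.3 The large deviation principle

Write $H(u,t)=\{z:\langle z,u\rangle\le t\}$. Let $w:\mathbb S\times\mathbb R\to[0,\infty)$ be continuous. For Borel $\mathcal A\subset\mathcal K$ define
$$M_n^w(\mathcal A)=\int\mathbf 1\Big\{\bigcap_{i=1}^nH(u_i,t_i)\text{ is a $d$-polytope with $n$ facets and belongs to }\mathcal A\Big\}\prod_{i=1}^n w(u_i,t_i)\,du_i\,dt_i .$$

By Alexandrov's theorem, a convex function has a second-order Taylor expansion almost everywhere. We denote the resulting Hessian by $\nabla^2$. Let $f_K(u)$ be the determinant of $\nabla^2h_K(u)$ restricted to $u^\perp$. This is the density of the absolutely continuous part of the surface area measure $S_K$. (See [S] for this and for the classical inequalities used below.) Put
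$$\Omega_w(K)=\int_{\mathbb S}w(u,h_K(u))^\alpha f_K(u)^{1/(d+1)}\,du,\qquad I_w(K)=b\,\Omega_w(K)^{1/\alpha}.$$
For a sequence $a_n\ge0$, let $R^+(a_n)$ and $R^-(a_n)$ be the upper and lower limits of $n^{2/m}a_n^{1/n}$.

**Theorem 5.** Let $K\in\mathcal K$.

(a) For every $\delta>0$ there is an open neighbourhood $\mathcal U$ of $K$ with $R^+(M_n^w(\mathcal U))\le I_w(K)+\delta$.

(b) If $w(u,h_K(u))>0$ for all $u$, then $R^-(M_n^w(\mathcal U))\ge I_w(K)$ for every open neighbourhood $\mathcal U$ of $K$.

No regularity of $K$ is assumed. Since $R^+$ of a finite sum is the largest of the individual values, (a) and a finite subcover give:
$$\text{if $\mathcal A$ is compact and $I_w<c$ on $\mathcal A$, then }R^+(M^w_n(\mathcal A))<c.\tag{1.1}$$

The planar theory ([B1], and [VZ] for lattice polygons) rests on explicit computations for convex chains. We replace these by a pressure functional on convex functions. Its subadditivity, affine covariance and semicontinuity force it to be at most a multiple of affine surface area. A gluing construction then attains the same multiple.

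Block decompositions with fixed boundary values are standard in statistical mechanics. Elvey Price and Park [EP] recently used one for random antichains, together with an exponential tilt like the one in Section 5.

## 2. The constant $b$

The letter $C$ denotes constants that may change from line to line.

Call a tuple of points *convex* if all its points lie on the boundary of its convex hull. Up to a null set this is the same as convex position. Points on the graph of a convex function form a convex tuple. Bárány's upper bound [B2] states that for every convex body $D\subset\mathbb R^d$ and every $n\ge1$,
$$\big|\{\text{convex tuples in }D^n\}\big|\le\big(C\,|D|\,n^{-2/m}\big)^n,\qquad C=C(d).\tag{2.1}$$

From $k!\le ek(k/e)^k$ we get $\sum_{k\ge1}(x/k)^k\le xe^{x/e}$ for $x\ge0$. As $1/\alpha>1$, it follows that
$$1+\sum_{k\ge1}(x/k)^{k/\alpha}\le\big(1+xe^{x/e}\big)^{1/\alpha}.\tag{2.2}$$

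On $\mathbb R^m$ let $q(x)=|x|^2/2$ and $U=[-\frac12,\frac12]^m$. A *bump* is a function $g:\mathbb R^m\to\mathbb R$, with compact support in the interior of $U$, such that $q+g$ is convex. All bumps satisfy $|g|\le C(d)$. Indeed, on $U$ the function $q+g$ lies below $\max_{\partial U}q$ and above the tangent plane of $q$ at any point of $\partial U$. Put
$$E_k=\big\{\big((x_i,g(x_i))\big)_{i\le k}:\ x_i\in U,\ g\text{ a bump}\big\}\subset\mathbb R^{dk},\qquad e_k=\frac{|E_k|}{k!},$$
and define
$$\gamma=\sup_{k\ge1}\,k\,e_k^{\alpha/k},\qquad b=\gamma^{1/\alpha}/e .\tag{2.3}$$

The set $E_k$, like the similar sets in Section 3, is $\sigma$-compact by Arzelà–Ascoli and hence measurable. Small smooth bumps can take arbitrary small values at $k$ distinct interior points, so $e_k>0$ for all $k$. The shear $(x,y)\mapsto(x,y+q(x))$ preserves volume and maps $E_k$ to convex tuples in a fixed box. Thus (2.1) gives $e_k\le(C/k)^{k/\alpha}$, and $0<\gamma<\infty$.

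## 3. The pressure of a convex function

Let $\varphi:\mathbb R^m\to\mathbb R$ be convex and let $D\subset\mathbb R^m$ be a convex body. Consider the tuples in $(D\times\mathbb R)^n$ that lie on the graph of some convex $\psi:\mathbb R^m\to\mathbb R$ with $|\psi-\varphi|\le\varepsilon$ on $D$. Let $V_n(\varphi,D,\varepsilon)$ be their measure divided by $n!$. Define
$$\Xi_\lambda(\varphi,D,\varepsilon)=1+\sum_{n\ge1}\lambda^nV_n(\varphi,D,\varepsilon),\qquad \Pi(\varphi,D)=\lim_{\varepsilon\downarrow0}\ \limsup_{\lambda\to\infty}\ \lambda^{-\alpha}\log\Xi_\lambda(\varphi,D,\varepsilon).$$
The limit in $\varepsilon$ is monotone.

**Lemma 3.1.**

1. If $D$ is a finite union of convex bodies $D_j$, then $\Pi(\varphi,D)\le\sum_j\Pi(\varphi,D_j)$.
2. If $T$ is an affine bijection of $\mathbb R^m$, $a>0$ and $\ell$ is an affine function, then $\Pi(a\varphi\circ T^{-1}+\ell,TD)=(a|\det T|)^\alpha\,\Pi(\varphi,D)$.
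3. If $|\varphi-\ell|\le h$ on $D$ for an affine $\ell$, then $\Pi(\varphi,D)\le C(d)\,(|D|h)^\alpha$.
4. If $\varphi_j\to\varphi$ uniformly on $D$, then $\limsup_j\Pi(\varphi_j,D)\le\Pi(\varphi,D)$.

*Proof.* (1) Assign each point to the first $D_j$ containing its horizontal coordinate, and forget all constraints between different groups. The multinomial formula gives $\Xi_\lambda(\varphi,D,\varepsilon)\le\prod_j\Xi_\lambda(\varphi,D_j,\varepsilon)$.

(2) The map $(x,y)\mapsto(Tx,ay+\ell(Tx))$ matches the two sets of tuples, with $\varepsilon$ replaced by $a\varepsilon$. Its Jacobian $a|\det T|$ is absorbed into $\lambda$.

(3) The tuples are convex and lie in a convex body of volume $2|D|(h+\varepsilon)$. By (2.1), $\lambda^nV_n\le(x/n)^{n/\alpha}$ with $x=(C\lambda|D|(h+\varepsilon))^\alpha$. Now apply (2.2).

(4) For large $j$ we have $\Xi_\lambda(\varphi_j,D,\varepsilon)\le\Xi_\lambda(\varphi,D,2\varepsilon)$ for all $\lambda$. ∎

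Put $\beta=\Pi(q,U)$, which is finite by (3). For a positive semidefinite matrix $A$ let $q_A(x)=\langle Ax,x\rangle/2$.

**Lemma 3.2.** $\Pi(q_A,D)\le\beta(\det A)^{1/(d+1)}|D|$.

*Proof.* First let $q_A=q$. Cut $D$ by a grid of cubes of side $r$, and note that $(m+2)\alpha=m$. By (2), each whole cube has pressure $\beta r^m$. By (3), each of the $o(r^{-m})$ boundary pieces has pressure at most $Cr^m$. Apply (1) and let $r\to0$.

If $A$ is invertible, apply (2) with $T=A^{-1/2}$ and use $(1-\alpha)/2=1/(d+1)$.

If $A$ is singular, cut $D$ into $O(r^{1-m})$ tubes parallel to a vector of $\ker A$, with cubical cross-sections of side $r$. Each piece has volume $O(r^{m-1})$, and on it $q_A$ is within $O(r^2)$ of an affine function. By (1) and (3),
$$\Pi(q_A,D)=O\big(r^{1-m+(m+1)\alpha}\big)=O\big(r^{2/(m+2)}\big).$$
Let $r\to0$. ∎

**Proposition 3.3.** For every convex $\varphi:\mathbb R^m\to\mathbb R$ and every axis-parallel cube $D$,
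$$\Pi(\varphi,D)\le\beta\int_D(\det\nabla^2\varphi)^{1/(d+1)}dx .$$

*Proof.* Divide $D$ dyadically into cubes $Q=c_Q+rU$. Let $G_r$ be the function equal to $\Pi(\varphi,Q)/|Q|$ on each $Q$. By Lemma 3.1(1), $\Pi(\varphi,D)\le\int_DG_r$.

*Pointwise bound.* By Lemma 3.1(2), $G_r=\Pi(\varphi_Q,U)$ on $Q$, where $\varphi_Q(z)=r^{-2}\varphi(c_Q+rz)$. Suppose $\varphi$ has a second-order expansion at $x$, with Hessian $A$, and let $Q\ni x$. After subtracting affine functions, $\varphi_Q\to q_A$ uniformly on $U$ as $r\to0$. Lemmas 3.1(4) and 3.2 therefore give
$$\limsup_{r\to0}G_r(x)\le G(x):=\beta(\det\nabla^2\varphi(x))^{1/(d+1)}\qquad\text{for a.e. }x.$$

*Uniform integrability.* Here constants may depend on $\varphi$ and $D$. Let
$$a_Q=\sum_{v\in\{\pm1\}^m}\big(\varphi(c_Q+rv/2)-\varphi(c_Q)\big).$$
If $\ell$ is a supporting affine function of $\varphi$ at $c_Q$, then $a_Q$ is the sum of the values of $\varphi-\ell$ at the vertices of $Q$. Hence $0\le\varphi-\ell\le a_Q$ on $Q$. Lemma 3.1(3) gives $G_r\le C(a_Q/r^2)^\alpha$ on $Q$.

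Fix $v$. The centres split into $O(r^{1-m})$ chains $c,c+rv,c+2rv,\dots$. Along the line through a chain, the successive increments of $\varphi$ with step $rv/2$ are nondecreasing, and each is $O(r)$. So the second differences
$$\varphi(c_Q+rv/2)+\varphi(c_Q-rv/2)-2\varphi(c_Q)$$
sum to $O(r)$ along each chain. Summing over chains and over $v$ gives $\sum_Qa_Q\le Cr^{2-m}$. Consequently
$$\int_DG_r^{1/\alpha}\le Cr^{m-2}\sum_Qa_Q\le C .$$

Since $1/\alpha>1$, the functions $(G_r-G)_+$ are uniformly integrable. They tend to $0$ almost everywhere, hence in $L^1$. ∎

The next lemma shows that fixing the boundary values costs no pressure. This is why our upper and lower bounds match.

**Lemma 3.4.** $\beta\le\gamma/(e\alpha)$.

*Proof.* Fix $\delta\in(0,1)$ and let $U'=(1-\delta)U$. Choose a smooth $\chi:\mathbb R^m\to[0,1]$ that equals 1 on $U'$ and is supported in the interior of $U$. Let $\varepsilon$ be so small that $q-3\varepsilon\chi$ is convex.

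Given a convex $\psi$ with $|\psi-q|\le\varepsilon$ on $U$, set
$$\tilde\psi=\max(\psi-2\varepsilon,\ q-3\varepsilon\chi)\ \text{ on }U,\qquad \tilde\psi=q\ \text{ off }U .$$
Then $\tilde\psi=q$ outside the support of $\chi$. So $\tilde\psi$ is locally convex, hence convex, and $\tilde\psi-q$ is a bump. On $U'$ we have $\tilde\psi=\psi-2\varepsilon$. Therefore the volume-preserving map $(x,y)\mapsto(x,y-2\varepsilon-q(x))$, which does not depend on $\psi$, sends any $k$ points on the graph of $\psi$ over $U'$ to a tuple in $E_k$.

Cover $U\setminus U'$ by $2m$ slabs $D_j\subset U$ of volume $\delta/2$ each. Grouping the points as in Lemma 3.1(1) gives
$$\Xi_\lambda(q,U,\varepsilon)\le\Big(1+\sum_{k\ge1}\lambda^ke_k\Big)\prod_j\Xi_\lambda(q,D_j,\varepsilon).$$
By (2.3), $\lambda^ke_k\le(\gamma\lambda^\alpha/k)^{k/\alpha}$. So (2.2) and Lemma 3.2 yield $\beta\le\gamma/(e\alpha)+m\delta\beta$. Let $\delta\to0$. ∎

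## 4. Proof of Theorem 5

### Charts

Each of the $2d$ facets of $[-1,1]^d$ gives a chart for the space of half-spaces. We describe the chart for the top facet.

For $x\in[-1,1]^m$ put $\sigma=(1+|x|^2)^{1/2}$ and $u=(x,1)/\sigma$. Let $(x,y)$ represent the half-space $H(u,y/\sigma)$. It supports $K$ exactly when $y=\varphi_K(x)$, where $\varphi_K(x)=h_K((x,1))$ is a convex function on $\mathbb R^m$.

We have $du=\sigma^{-d}dx$. So the measure $w\,du\,dt$ has density
$$\tilde w(x,y)=\sigma^{-d-1}w(u,y/\sigma).$$
The Hessian of $h_K$ is homogeneous of degree $-1$ and annihilates $u$. The orthogonal projection of $\mathbb R^m\times\{0\}$ onto $u^\perp$ has Jacobian $1/\sigma$. Thus $\det\nabla^2\varphi_K(x)=\sigma^{-d-1}f_K(u)$, and
$$\Omega_w(K)=\sum_{\text{charts}}\int_{[-1,1]^m}\tilde w(x,\varphi_K(x))^\alpha\,(\det\nabla^2\varphi_K(x))^{1/(d+1)}\,dx.\tag{4.1}$$

Below, $(D_j)$ is a finite subdivision of all $2d$ facets into small cubes. On $D_j$, the functions $\varphi_K$ and $\tilde w$ are those of the chart containing $D_j$.

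### The upper bound

Fix $S>\Omega_w(K)$. By (4.1), we can choose the subdivision and numbers $w_j>\max_{x\in D_j}\tilde w(x,\varphi_K(x))$ such that
$$\sum_jw_j^\alpha\int_{D_j}(\det\nabla^2\varphi_K)^{1/(d+1)}dx<S.$$
Let $\mathcal U=\{P:d_H(P,K)<\varepsilon\}$. If $P\in\mathcal U$ is a polytope, its facet half-spaces lie on the graph of $\varphi_P$, and $|\varphi_P-\varphi_K|\le\sqrt d\,\varepsilon$ on each $D_j$. Grouping the half-spaces by cubes gives, for small $\varepsilon$,
$$\sum_n\frac{\lambda^n}{n!}M_n^w(\mathcal U)\le\prod_j\Xi_{\lambda w_j}(\varphi_K,D_j,\sqrt d\,\varepsilon).$$
By Proposition 3.3 and Lemma 3.4, we can fix $\varepsilon$ so that the right side is at most $\exp(\gamma S\lambda^\alpha/(e\alpha))$ for all large $\lambda$.

Keep only the $n$-th term and take $\lambda^\alpha=en/(\gamma S)$. This gives $M_n^w(\mathcal U)\le n!\,(\gamma S/n)^{n/\alpha}$ for large $n$. By Stirling's formula, $R^+(M_n^w(\mathcal U))\le bS^{1/\alpha}$, which proves (a).

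### The lower bound

**Step 1: smoothing.** Let $\zeta_\delta$ be smooth probability densities on $SO(d)$ that concentrate at the identity as $\delta\to0$. Define $K_\delta$ by
$$h_{K_\delta}(z)=\int h_K(\vartheta z)\,\zeta_\delta(\vartheta)\,d\vartheta+\delta|z| .$$
Then $K_\delta\to K$. The function $h_{K_\delta}$ is smooth off the origin, and its Hessian at $u$ is positive definite on $u^\perp$.

Fatou's lemma, applied to the nonnegative second difference quotients, gives the matrix inequality
$$\nabla^2h_{K_\delta}(u)\ge\int\vartheta^{\mathsf T}\,\nabla^2h_K(\vartheta u)\,\vartheta\ \zeta_\delta(\vartheta)\,d\vartheta.$$
The function $\det^{1/(d+1)}$ is concave and nondecreasing on positive semidefinite $m\times m$ matrices. Hence
$$f_{K_\delta}(u)^{1/(d+1)}\ge\int f_K(\vartheta u)^{1/(d+1)}\zeta_\delta(\vartheta)\,d\vartheta .$$
The right side tends to $f_K^{1/(d+1)}$ in $L^1(\mathbb S)$, so $\liminf_{\delta\to0}\Omega_w(K_\delta)\ge\Omega_w(K)$. For small $\delta$, the body $K_\delta$ lies in $\mathcal U$ and satisfies the positivity hypothesis. We may therefore assume that in every chart $\varphi_K$ is smooth with positive definite Hessian.

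**Step 2: blocks.** Choose a fine subdivision $(D_j)$. For each $j$ choose a positive definite matrix $A_j$ with $A_j\le\nabla^2\varphi_K$ on $D_j$, and a number $0<w_j<\min_{x\in D_j}\tilde w(x,\varphi_K(x))$. By (4.1), we can make
$$S=\sum_j|D_j|\,w_j^\alpha(\det A_j)^{1/(d+1)}$$
as close to $\Omega_w(K)$ as we like. Fix these choices and an integer $k\ge1$.

For small $v>0$ define $s_j>0$ by
$$w_j\,s_j^{m+2}(\det A_j)^{-1/2}=v.$$
Take a lattice tiling of $\mathbb R^m$ by translates of $s_jA_j^{-1/2}U$, and call the tiles contained in the interior of $D_j$ *blocks*. As $v\to0$, the total number of blocks is asymptotic to
$$\sum_j|D_j|\,s_j^{-m}(\det A_j)^{1/2}=Sv^{-\alpha}.$$

Let $N=\lceil n/k\rceil$. We can thus choose $v=v_n\sim(Sk/n)^{1/\alpha}$ so that the number of blocks is at least $N$ and at most $N+o(n)$. Keep exactly $N$ blocks. Allot $k$ points to each block except the last, and allot $k'=n-(N-1)k\in[1,k]$ points to the last.

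**Step 3: filling the blocks.** A block in $D_j$ has the form $TU$, with $Tz=c+s_jA_j^{-1/2}z$. Fill it with the image of an arbitrary tuple of $E_k$ (or of $E_{k'}$, for the last block) under the map
$$(z,y)\mapsto\big(Tz,\ \varphi_K(Tz)+s_j^2y\big).$$
This map has Jacobian $v/w_j$. Since bumps are uniformly bounded, $\tilde w\ge w_j$ at all image points once $n$ is large. Counting the assignments of labels to blocks, the $n$-tuples of half-spaces obtained in this way have total weight at least
$$n!\,v^n\,e_k^{N-1}e_{k'}.\tag{4.2}$$

**Step 4: almost all these tuples are counted by $M_n^w(\mathcal U)$.** In each block choose a bump $g$ that realizes the given tuple, and add $s_j^2\,g\circ T^{-1}$ to $\varphi_K$. The result is convex on the block, because
$$\varphi_K+s_j^2\,g\circ T^{-1}=(\varphi_K-q_{A_j})+s_j^2\,(q+g)\circ T^{-1}+\text{an affine function}.$$
Each change has compact support in the interior of its block. Extending by homogeneity, we get a continuous 1-homogeneous function that is locally convex on $\mathbb R^d\setminus\{0\}$. It is convex on every segment that avoids $0$, and by continuity on every segment. So it is the support function of some $K'\in\mathcal K$. We have $d_H(K',K)\le C\max_js_j^2\to0$, and all $n$ half-spaces support $K'$.

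Let $P\supset K'$ be their intersection. The retained blocks have diameter $o(1)$ and cover all but measure $o(1)$ of each chart. Hence the normals $u_i$ are $\delta_n$-dense in $\mathbb S$ for a deterministic sequence $\delta_n\to0$. If $K'\subset rB$, this gives $P\subset r(1-\delta_n)^{-1}B$. So $h_P$ and $h_{K'}$ are uniformly Lipschitz, and they agree at every $u_i$. It follows that $d_H(P,K')\le C\delta_n$, and $P\in\mathcal U$ for large $n$.

For almost every tuple, any $d$ of the normals are linearly independent and no $d+1$ of the hyperplanes have a common point. Then the constraints active at any point of $P$ are linearly independent, so every hyperplane that touches $P$ carries a facet. Thus $F(P)=n$.

Now (4.2) and Stirling's formula give
$$R^-(M_n^w(\mathcal U))\ge e^{-1}\big(S\,k\,e_k^{\alpha/k}\big)^{1/\alpha}.$$
Take the supremum over $k$ and let $S\to\Omega_w(K)$. This proves (b). ∎

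## 5. Voronoi cells: proof of Theorem 1

A point $x=2tu$ of $\eta$ contributes the half-space $H(u,t)$ to $Z$. Under this correspondence, Lebesgue measure becomes $w\,du\,dt$ with $w(u,t)=2^d\max(t,0)^{d-1}$. For $K\ni0$, the points whose bisectors with $0$ cut $K$ fill a set of volume
$$\Phi(K)=\frac{2^d}d\int h_K^d\,du.$$
The multivariate Mecke formula gives
$$\mathbb P(F(Z)=n,\ Z\in\mathcal A)=\frac1{n!}\int_{\mathcal A}e^{-\Phi}\,dM_n^w.$$

Let $\Sigma=\{K\in\mathcal K:0\in K,\ \Phi(K)=1\}$, which is compact, and let $\hat Z=\Phi(Z)^{-1/d}Z$. For $\mathcal S\subset\Sigma$ write $[0,1]\mathcal S=\{sK:0\le s\le1,\ K\in\mathcal S\}$. Since $M_n^w$ is homogeneous of degree $dn$ and $\Phi$ of degree $d$, we obtain the well-known factorization
$$\mathbb P\big(F(Z)=n,\ \hat Z\in\mathcal S,\ \Phi(Z)\in dt\big)=M_n^w([0,1]\mathcal S)\,\frac{t^{n-1}e^{-t}}{(n-1)!}\,dt.\tag{5.1}$$
Dilations do not change normals, so (5.1) remains true when a condition on the facet normals is imposed on both sides.

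**Lemma 5.1.** If $0\in K$ and $K\ne\{0\}$, then $I_w(K)\le\Lambda\,\Phi(K)$, with equality exactly for balls centred at $0$.

*Proof.* Write $h=h_K\ge0$. By Hölder's inequality,
$$\Omega_w(K)=2^{d\alpha}\int(hf_K)^{\frac1{d+1}}(h^d)^{\frac{d-2}{d+1}}du\le2^{d\alpha}\Big(\int hf_K\,du\Big)^{\frac1{d+1}}\Big(\int h^d\,du\Big)^{\frac{d-2}{d+1}}\omega^{\frac2{d+1}}.$$
The inequalities of Urysohn and Jensen give
$$\int hf_K\,du\le\int h\,dS_K=d\,|K|\le\omega\Big(\frac1\omega\int h\,du\Big)^d\le\int h^d\,du .$$
Hence $\Omega_w(K)\le(d\,\Phi(K))^\alpha\omega^{2/(d+1)}$, which is the claim. Jensen's inequality is strict unless $h$ is constant. If $h$ is constant, every step is an equality. ∎

**The probability.** The centred ball in $\Sigma$ is $K_*=r_1B$. For $0<s<1$, the ball $sK_*$ is an interior point of $[0,1]\Sigma$. So (5.1) and Theorem 5(b) give $R^-(p_n)\ge s^d\Lambda$, and we let $s\to1$. Lemma 5.1 and (1.1) give $R^+(p_n)\le\Lambda$.

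**The shape.** Let $\mathcal S\subset\Sigma$ be closed with $K_*\notin\mathcal S$. Then $I_w<\Lambda$ on the compact set $[0,1]\mathcal S$. By (1.1), $\mathbb P(\hat Z\in\mathcal S\mid F(Z)=n)$ is exponentially small.

By (5.1), given $F(Z)=n$, the variable $\Phi(Z)$ is Gamma distributed with shape parameter $n$. So $\Phi(Z)/n$ lies in any fixed neighbourhood of 1 except with exponentially small probability. Since $n^{1/d}K_*=r_nB$, the two inclusions follow.

**The normals.** We may assume $\int g\,du=0$, and it suffices to bound the upper tail. Let $w_\theta(u,t)=e^{\theta g(u)}w(u,t)$. Then
$$I_{w_\theta}(K_*)=\Lambda\Big(\frac1\omega\int e^{\alpha\theta g}\,du\Big)^{1/\alpha}=\Lambda\big(1+O(\theta^2)\big).$$
Fix $\theta>0$ so small that this is less than $\Lambda e^{\theta\varepsilon/2}$. By Theorem 5(a), $K_*$ has an open neighbourhood $\mathcal U$ with $R^+(M_n^{w_\theta}(\mathcal U))\le\Lambda e^{\theta\varepsilon/2}$. Markov's inequality and (5.1) give
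$$\mathbb P\Big(F(Z)=n,\ \sum_i g(u_i)>\varepsilon n\Big)\le e^{-\theta\varepsilon n}M_n^{w_\theta}(\mathcal U)+M_n^w\big([0,1]\Sigma\setminus\mathcal U\big).$$
Both terms have $R^+<\Lambda$, the second by (1.1). ∎

## 6. Extremes: proof of Theorem 2

We use the known estimate $p_{n+1}\le Cn^{-2/m}p_n$ for large $n$. It is stated in [BC, Section 2.2] and proved in [Bo, Chapter 5]. It implies
$$\bar p_n\sim p_n,\qquad \bar p_{n+1}/\bar p_n\to0.\tag{6.1}$$

A *band of half-width $s$* is a set $\{u\in\mathbb S:|\langle u,v\rangle-a|\le s\}$ with $v\in\mathbb S$ and $a\in\mathbb R$. Fix $\varepsilon\in(0,\frac13)$ so small that every band of half-width $6\varepsilon$ has measure at most $\omega/4$. Write $r=r_n$. Call a nucleus $x$ *good* if:

- its cell has exactly $n$ facets;
- its cell lies between $x+(1-\varepsilon)rB$ and $x+(1+\varepsilon)rB$;
- every band of half-width $4\varepsilon$ contains at most $n/2$ of its facet normals.

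By compactness there are finitely many continuous functions $\mathbb S\to[0,1]$, each of mean at most $1/4$, such that on every band of half-width $4\varepsilon$ one of them equals 1. So Theorem 1 and (6.1) give
$$\mathbb P(0\text{ is good in }\eta\cup\{0\})=(1-o(1))\,\bar p_n.\tag{6.2}$$

The Delaunay neighbours of a good nucleus lie at distances between $2(1-\varepsilon)r$ and $2(1+\varepsilon)r$ from it, and no other nucleus is closer than $2(1-\varepsilon)r$. Points outside $x+3rB$ have bisectors that miss $x+(1+\varepsilon)rB$. Hence whether $x$ is good depends only on the points in $x+3rB$.

**Lemma 6.1.** For large $n$, uniformly in $y\ne0$,
$$\mathbb P(0\text{ and }y\text{ are good in }\eta\cup\{0,y\})\le C^nn^{-3n/m}.$$

*Proof.* Suppose both are good, so that $|y|\ge2(1-\varepsilon)r$. Let $z$ be a common neighbour, and put $u=z/|z|$ and $v=y/|y|$. Then
$$\big|2\langle z,y\rangle-|y|^2\big|=\big||z|^2-|z-y|^2\big|\le16\varepsilon r^2,\qquad |z-2ru|\le2\varepsilon r.$$
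It follows that
$$\Big|\langle u,v\rangle-\frac{|y|}{4r}\Big|\le\varepsilon+\frac{2\varepsilon}{1-\varepsilon}\le4\varepsilon.$$
So there are at most $n/2$ common neighbours. Consequently $\eta$ contains two disjoint sets, one of $j_1=n-1$ neighbours of $0$ and one of $j_2=\lceil n/2\rceil-1$ neighbours of $y$.

Let $\Gamma_j$ be the set of $j$-tuples in the annulus $\{2(1-\varepsilon)r\le|z|\le2(1+\varepsilon)r\}$ whose images under the inversion $z\mapsto z'=2rz/|z|^2$ form a convex tuple. This inversion sends the neighbours of $0$ to the vertices of $r$ times the polar body of its cell. So the first set lies in $\Gamma_{j_1}$, and likewise the second lies in $y+\Gamma_{j_2}$.

The inversion maps the annulus into $2B$, with $dz\le Cr^d\,dz'\le Cn\,dz'$. By (2.1), for $n/3\le j\le n$,
$$\frac{|\Gamma_j|}{j!}\le\frac{(Cn\,j^{-2/m})^j}{j!}\le C^nn^{-2j/m}.$$
By the Mecke formula, the expected number of such pairs of disjoint sets is $|\Gamma_{j_1}||\Gamma_{j_2}|/(j_1!\,j_2!)$. Since $j_1+j_2\ge3n/2-2$, the lemma follows. ∎

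**Proof of (a).** By (6.2), the expected number of nuclei in $W_\rho$ that have degree at least $n$ but are not good tends to 0. So it suffices to treat the good nuclei.

Divide $W_\rho$ into congruent cubes $Q$ with side in $[\frac12,1]$. Let $X_Q$ be the number of good nuclei in $Q$. For large $n$ we have $X_Q\in\{0,1\}$, and $\mathbb EX_Q=(1-o(1))\bar p_n|Q|$. Write $Q\sim Q'$ if the two cubes are within distance $6r$ of each other. Each $Q$ has $O(n)$ such cubes $Q'$, and $X_Q$ is independent of the family $(X_{Q'})_{Q'\not\sim Q}$.

By the Chen–Stein bound [AGG, Theorem 2], the total variation distance between $(X_Q)$ and a family of independent Poisson variables with the same means is at most a constant times
$$\sum_{Q\sim Q'}\mathbb EX_Q\,\mathbb EX_{Q'}+\sum_{Q\sim Q',\,Q\ne Q'}\mathbb E[X_QX_{Q'}]\le C\rho n\big(\bar p_n^{\,2}+C^nn^{-3n/m}\big).$$
The last inequality uses the Mecke formula and Lemma 6.1. The bound tends to 0, because $\rho=O(1/\bar p_n)$ and $\bar p_n=(\Lambda+o(1))^nn^{-2n/m}$. After scaling by $\rho^{-1/d}$ the diameters of the cubes tend to 0, and (a) follows.

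**Proof of (b).** It suffices to consider sequences $\rho\to\infty$ and $n=n(\rho)$ along which $\rho\bar p_n\to\tau\in[0,\infty]$. The case $\tau=0$ follows from the first moment, and the case $0<\tau<\infty$ from (a).

Let $\tau=\infty$. Increasing $n$ if necessary, we may assume $n\to\infty$ while still $\rho\bar p_n\to\infty$. Apply (a) to the smaller window of volume $t/\bar p_n$. This gives $\limsup\mathbb P(\Delta_\rho<n)\le e^{-t}$ for every $t>0$.

**Proof of (c).** We follow Anderson's argument for discrete maxima [An]. Let $k=k_\rho$ be the largest integer with $\rho^2\bar p_k\bar p_{k+1}\ge1$. By (6.1),
$$(\rho\bar p_k)^2\ge\bar p_k/\bar p_{k+1}\to\infty,\qquad(\rho\bar p_{k+2})^2<\bar p_{k+2}/\bar p_{k+1}\to0.$$
So (b) gives concentration on $\{k,k+1\}$.

For large $\rho$ we have $\bar p_{k+2}\le1/\rho\le\bar p_k$. Theorem 1 then gives
$$\log\rho=k\Big(\frac2m\log k-\log\Lambda+o(1)\Big).$$
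Hence $\log k=\log\log\rho-\log\log\log\rho+\log\frac m2+o(1)$. Substituting this back gives the formula for $k_\rho$.

**Proof of (d).** By Theorem 1, $\rho\bar p_k\le\bar p_k/\bar p_{k+2}=e^{o(k)}$. So the expected number of nuclei in $W_\rho$ of degree $k$ or $k+1$ whose cells violate the stated inclusions is at most $\rho\bar p_ke^{-ck}$, which tends to 0. ∎

## 7. Hyperplane cells: proof of Theorem 3

Let the hyperplanes $\partial H(u,t)$, $t>0$, have intensity $w(u)\,du\,dt$, where $w$ is even, positive and continuous. Regard $w$ as a function on $\mathbb S\times\mathbb R$. The mean number of hyperplanes that hit $K$ is now $\Phi(K)=\int h_Kw\,du$.

Let $\Sigma$ now be the compact set of all $K\in\mathcal K$ with Steiner point $0$ and $\Phi(K)=1$. Let $\hat Y\in\Sigma$ be the homothetic copy of $Y$. For $\mathcal S\subset\Sigma$, let $\mathcal A_{\mathcal S}$ consist of the sets $x+sK$ with $K\in\mathcal S$ and $0\le s\le1$, subject to

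- $0\in x+sK$, in the case of the zero cell;
- $x\in[0,1]^d$, in the case of the typical cell.

If $\mathcal S$ is closed, then $\mathcal A_{\mathcal S}$ is compact. We have
$$\mathbb P(F(Y)=n,\ \hat Y\in\mathcal S)=a_n\,M_n^w(\mathcal A_{\mathcal S}).$$
Moreover, given $F(Y)=n$, the variable $\Phi(Y)$ is independent of $\hat Y$ and is Gamma distributed with shape parameter $n-n_0$. For the zero cell this follows exactly as (5.1) does, with $a_n=1$ and $n_0=0$. For the typical cell it is the Complementary Theorem of [BCR, Section 2], with $n_0=d$ and $a_n$ a constant multiple of $(n-d)!/n!$. In both cases $a_n^{1/n}\to1$.

Put $\Lambda'=\sup_\Sigma I_w>0$, and note that $I_w(x+sK)=sI_w(K)$. If $K\in\Sigma$ has $I_w(K)>0$, then $K$ has interior points. So for $0<s<1$ some translate of $sK$ is an interior point of $\mathcal A_\Sigma$. Theorem 5(b) gives $R^-(\mathbb P(F(Y)=n))\ge\Lambda'$.

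By Theorem 5(a) and compactness, $R^+(\mathbb P(F(Y)=n))$ is finite, so $\Lambda'<\infty$. By (1.1), this upper limit is at most $\Lambda'$. Thus the limit exists and equals $\Lambda'$. Also by (1.1), every closed $\mathcal S$ that contains no maximizer of $I_w$ has exponentially small probability given $F(Y)=n$.

In the isotropic case we may rescale so that $w=1$. Then $2\Phi/\omega$ is the mean width, and $Y^*=\omega\hat Y$. Hölder's inequality and the classical inequality between surface area and mean width give
$$\Omega_w(K)\le\omega^{\frac d{d+1}}\Big(\int f_K\,du\Big)^{\frac1{d+1}},\qquad\int f_K\,du\le S_K(\mathbb S)\le\omega\,\big(\Phi(K)/\omega\big)^m .$$
Thus $I_w\le b\,\omega^{2/m}$ on $\Sigma$, with equality for the ball. Conversely, equality forces $S_K$ to be a positive multiple of $du$, so $K$ is a ball by Minkowski's uniqueness theorem. This proves the statements about many facets.

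Finally, fix $n$ and choose $n'>n$ with $\mathbb P(F(Y)=n')>0$. Comparing the two Gamma tails shows that $\mathbb P(F(Y)=n\mid\Phi(Y)>a)\to0$ as $a\to\infty$. By conditional independence,
$$\mathbb P(\hat Y\in\mathcal S\mid\Phi(Y)>a)=\sum_n\mathbb P(\hat Y\in\mathcal S\mid F(Y)=n)\ \mathbb P(F(Y)=n\mid\Phi(Y)>a).$$
This tends to 0 for every closed $\mathcal S$ that does not contain the ball. ∎

## 8. Sylvester's problem: proof of Theorem 4

Let $N_n(\mathcal A)$ be the Lebesgue measure of the $n$-tuples in convex position whose convex hull belongs to $\mathcal A$. We claim that both parts of Theorem 5 hold for $N_n$ at every $L\in\mathcal K$, with rate $b\operatorname{as}(L)^{1/\alpha}$.

If $L$ has empty interior, then $|L+\varepsilon B|\to0$ as $\varepsilon\to0$, and the claim follows from (2.1).

Otherwise, translate so that $0$ is interior to $L$. Polarity is a homeomorphism on the open set of bodies that contain $0$ in their interior. It turns the vertex $x=u/t$ into the facet half-space $H(u,t)$, and $dx=t^{-d-1}du\,dt$. Choose $0<t_0<\min_{\mathbb S} h_{L^\circ}$ and put $w(u,t)=\max(t,t_0)^{-d-1}$. For all sufficiently small neighbourhoods $\mathcal U$ of $L$,
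$$N_n(\mathcal U)=M_n^w(\{P^\circ:P\in\mathcal U\}).$$
Moreover,
$$\Omega_w(L^\circ)=\int h_{L^\circ}^{\,1-d}\,f_{L^\circ}^{1/(d+1)}\,du=\operatorname{as}(L).$$
The last equality is Hug's duality formula [Hu], valid for every convex body with $0$ in its interior. (With $h=h_{L^\circ}$, for almost every $u$ the Gauss curvature of $\partial L$ at $u/h(u)$ is $f_{L^\circ}\,(h/|\nabla h|)^{d+1}$, and the surface element is $|\nabla h|\,h^{-d}du$.) The claim now follows from Theorem 5.

Let $\mathcal A=\{L\in\mathcal K:L\subset K\}$. This set is compact, and $s_n(K)=N_n(\mathcal A)$. Put $\Lambda''=b\sup_{\mathcal A}\operatorname{as}^{1/\alpha}$. It is positive, and it is finite by the affine isoperimetric inequality.

If $L\in\mathcal A$, $x$ is interior to $K$ and $0<\delta<1$, then $(1-\delta)L+\delta x$ is an interior point of $\mathcal A$. Its affine surface area tends to $\operatorname{as}(L)$ as $\delta\to0$. So $R^-(s_n(K))\ge\Lambda''$.

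The analogue of (1.1) for $N_n$ gives $R^+(s_n(K))\le\Lambda''$. It also shows that the supremum is attained, since otherwise this inequality would be strict. Applied to the compact set of $L\in\mathcal A$ at distance at least $\varepsilon$ from every maximizer, it gives the exponential concentration.

If $K$ is an ellipsoid and $L\subsetneq K$, then $|L|<|K|$, and the affine isoperimetric inequality gives $\operatorname{as}(L)<\operatorname{as}(K)$. ∎

## References

[AGG] R. Arratia, L. Goldstein, L. Gordon, Two moments suffice for Poisson approximations: the Chen–Stein method, *Ann. Probab.* 17 (1989), 9–25.

[An] C. W. Anderson, Extreme value theory for a class of discrete distributions with applications to some stochastic processes, *J. Appl. Probab.* 7 (1970), 99–113.

[B1] I. Bárány, Sylvester's question: the probability that $n$ points are in convex position, *Ann. Probab.* 27 (1999), 2020–2034.

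[B2] I. Bárány, A note on Sylvester's four-point problem, *Studia Sci. Math. Hungar.* 38 (2001), 73–77.

[BC] G. Bonnet, N. Chenavier, The maximal degree in a Poisson–Delaunay graph, *Bernoulli* 26 (2020); arXiv:1804.01416.

[BCR] G. Bonnet, P. Calka, M. Reitzner, Cells with many facets in a Poisson hyperplane tessellation, *Adv. Math.* 324 (2018); arXiv:1608.07979.

[BG] G. Bonnet, J. Gordon, Degrees in the $\beta$- and $\beta'$-Delaunay graphs, arXiv:2503.24024.

[Bo] G. Bonnet, *Poisson hyperplane tessellation: asymptotic probabilities of the zero and typical cells*, PhD thesis, Universität Osnabrück, 2016.

[CR] N. Chenavier, C. Y. Robert, Cluster size distributions of extreme values for the Poisson–Voronoi tessellation, arXiv:1607.04075.

[EP] A. Elvey Price, M. Park, The limit shape of uniform random antichains in $[0,1]^d$, arXiv:2611.30371.

[H1] H. J. Hilhorst, Asymptotic statistics of the $n$-sided planar Poisson–Voronoi cell. I. Exact results, *J. Stat. Mech.* (2005), P09005.

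[H2] H. J. Hilhorst, Heuristic theory for many-faced $d$-dimensional Poisson–Voronoi cells, arXiv:0906.4449.

[HC] H. J. Hilhorst, P. Calka, Random line tessellations of the plane: statistical properties of many-sided cells, *J. Stat. Phys.* 132 (2008); arXiv:0802.1869.

[HRS] D. Hug, M. Reitzner, R. Schneider, Large Poisson–Voronoi cells and Crofton cells, *Adv. Appl. Probab.* 36 (2004), 667–690.

[HS] D. Hug, R. Schneider, Asymptotic shapes of large cells in random tessellations, *Geom. Funct. Anal.* 17 (2007), 156–191.

[Hu] D. Hug, Curvature relations and affine surface area for a general convex body and its polar, *Results Math.* 29 (1996), 233–248.

[S] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

[VZ] A. Vershik, O. Zeitouni, Large deviations in the geometry of convex lattice polygons, *Israel J. Math.* 109 (1999), 13–27.
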